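\documentclass[preprint,aps]{revtex4}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Final state of a Bose-Einstein condensate beam: Free convolution and the limits of self-deceleration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The self-phase modulation of a one-dimensional Bose beam with repulsive contact interactions is followed to arbitrarily long times, starting from the exact Wigner-Moyal equation (WME). The beam may have any amplitude and any local velocity distribution, stable or unstable. Two results are proved in the quasi-classical limit: i) the final velocity distribution is the spatial integral of the free convolution of the initial local distribution with a semicircle law, whose radius is twice the local sound speed; ii) this distribution bounds the density and velocity of the beam at every intermediate time, and the bound is optimal. Neither result requires the quasi-classical kinetic equation to have a solution. They give a necessary and sufficient condition for part of the beam to be turned back, in terms of the kinetic dispersion relation of Bogoliubov oscillations.
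\end{abstract}

\maketitle

\section{Introduction}

Expansion along a waveguide has become a standard probe of ultra-cold Bose gases \cite{wilson}. As the gas expands, its interaction energy is converted into kinetic energy, and some atoms are pushed forward while others are held back. Mendon\c{c}a, Bingham and Shukla \cite{mbs} studied this self-phase modulation with the Wigner-Moyal equation (WME) and its quasi-classical limit. For a prescribed beam profile they found an energy shift growing like $t$, or like $\ln t$ when spreading is included, and they concluded that part of the beam is finally brought to rest.

The self-consistent problem is harder. The quasi-classical equation, now called the Vlasov-Benney equation \cite{benney,zakharov}, is ill-posed near unstable velocity distributions \cite{illposed}. It has been derived from the wave dynamics for short times, for single-stream, analytic or Penrose-stable data \cite{grenier,besse,hkr}. Quasi-classical limits of mixed states extending to $t=\infty$ were recently obtained for small perturbations in three dimensions, with less singular interactions \cite{hadama,smith}.

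More is known for a single wave function in one dimension. Inverse scattering expresses the final velocity distribution through the transmission coefficient \cite{zm,bezzaz}, and gives the quasi-classical limit of a class of cold flows beyond wave breaking \cite{jlm}. For gases released from a ground state, the local density approximation gives the final distribution as a superposition of local Bethe distributions, which are semicircles for weakly coupled bosons \cite{campbell}. To our knowledge, no corresponding law has been given for a general initial distribution in phase space.

In this paper we derive such a law. We work with an exact invariant of the WME, which we control uniformly in $\hbar$, and take the quasi-classical limit only at $t=0$. Shocks and instabilities at later times are then no obstacle. The invariant is the logarithm of Manakov's transmission coefficient \cite{manakov}, whose formal relation to Benney's conservation laws is due to Zakharov \cite{zakharov}. We prove that its limit is a free convolution, that it gives the final state of the beam, and that it bounds the flow at all times.

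The paper is arranged as follows. Section 2 states the model and the assumptions, and introduces the invariant. The final velocity distribution is obtained in Section 3, equations (\ref{nu}) and (\ref{main}). The bound at finite times is obtained in Section 4, equation (\ref{convex}). In Section 5 we relate the extreme velocities to the Bogoliubov oscillations and find the stopping condition. Section 6 discusses the scope of the results.

\section{Wigner-Moyal equation and its invariant distribution}

We set the atomic mass equal to one and, as in \cite{mbs}, neglect the axial potential. To describe a beam with a velocity spread we allow the wave function $\psi(z,t)$ to have finitely or infinitely many components, so that it takes values in a separable Hilbert space. The components may be the orbitals of a density matrix, or internal states with a common scattering length. The inner product $\langle\cdot,\cdot\rangle$ sums over components only and is linear in its second argument, and $\|\cdot\|_r$ is the $L^r$ norm in $z$. The Gross-Pitaevskii equation reads
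\begin{equation}
i\hbar\,\partial_t\psi=\tfrac12P^2\psi+g\rho\,\psi,\qquad P=-i\hbar\,\partial_z,\qquad \rho=|\psi|^2,\qquad g>0 .
\label{gpe}
\end{equation}
It conserves $N=\|\psi\|_2^2$ and $E=\frac12\|P\psi\|_2^2+\frac g2\|\rho\|_2^2$, and its current is $j={\rm Re}\langle\psi,P\psi\rangle$. Data in the Sobolev space $H^1$ give global solutions, which depend continuously on the data and retain higher regularity and finite variance. The usual proofs \cite{cazenave} do not depend on the number of components.

The Wigner function
\begin{equation}
W(z,v,t)=\frac1{2\pi}\int\langle\psi(z-\hbar s/2,t),\psi(z+\hbar s/2,t)\rangle\,e^{-ivs}\,ds
\end{equation}
obeys the WME
\begin{equation}
(\partial_t+v\,\partial_z)W=\frac{2g}{\hbar}\,\rho\,\sin\Big(\frac\hbar2\overleftarrow{\partial_z}\,\overrightarrow{\partial_v}\Big)W .
\end{equation}
Replacing the sine by its argument gives the kinetic equation of \cite{mbs}. We shall not make this replacement. Our observables are the velocity distribution $\mu_t^\hbar$, which is the $v$-marginal of $W$, and the time-of-flight distribution $\theta_t^\hbar$, which is the distribution of $z/t$ with weight $\rho\,dz$.

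Let us consider a family of initial states $\psi_0^\hbar$, where $\hbar\in(0,1]$ is measured in the macroscopic units of the beam. We make two assumptions. The first is that, for some constants $K$ and $B$ of any size,
\begin{equation}
|\psi_0^\hbar|^2\le K,\qquad \int(1+z^2)|\psi_0^\hbar|^2\,dz+E^\hbar\le B .
\label{h1}
\end{equation}
The second is that there are positive measures $f(z,dv)$ such that, for each real $s$,
\begin{equation}
C^\hbar(z,s)\equiv\langle\psi_0^\hbar(z),\psi_0^\hbar(z-\hbar s)\rangle\ \longrightarrow\ C(z,s)\equiv\int e^{-ivs}f(z,dv)\quad\text{in }L^1(dz)
\label{h2}
\end{equation}
as $\hbar\to0$. In other words, the initial velocity averages of $W$ converge in mean to those of $f$. We write $\rho_0(z)=\int f(z,dv)$ for the initial density, assumed not to vanish identically, and $c_s(z)=\sqrt{g\rho_0(z)}$ for the Bogoliubov sound speed.

These assumptions hold for a cold beam $A(z)e^{iv_0z/\hbar}$ with smooth localized amplitude, and for a finite incoherent mixture of such beams. In fact, every $f$ with bounded density and finite $\iint(1+z^2+v^2)f\,dz$ is obtained in this way. To see this, take as components the wave packets $(\pi\hbar)^{-1/4}e^{-(z-y)^2/2\hbar+ivz/\hbar}$, weighted by $f(y,dv)\,dy$. Then $C^\hbar(\cdot,s)$ is $e^{-\hbar s^2/4}$ times the convolution of $C(\cdot,s)$ with a Gaussian of mean $\hbar s/2$ and variance $\hbar/2$, and (\ref{h1}) and (\ref{h2}) follow.

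We describe a finite positive measure $\mu$ by its Cauchy transform
\begin{equation}
S_\mu(\lambda)=\int\frac{\mu(dv)}{\lambda-v},\qquad \eta\equiv{\rm Im}\,\lambda>0 ,
\end{equation}
and use three standard facts \cite{akhiezer}.

(a) An analytic function $S$ with ${\rm Im}\,S\le0$ and $|S|\le{\rm const}/\eta$ is the transform of a unique finite positive measure. Its mass is $\lim_{\eta\to\infty}i\eta S(i\eta)$, and it is the weak limit of $-\pi^{-1}{\rm Im}\,S(v+i\eta)\,dv$ as $\eta\to0$.

(b) If also $S=m_0/\lambda+m_1/\lambda^2+O(\eta^{-3})$ on the imaginary axis, with $m_0,m_1$ real, then the measure has mass $m_0$, first moment $m_1$ and finite second moment.

(c) If the masses of a sequence of measures tend to that of $\mu$, and their transforms tend to $S_\mu$ on some half-plane $\eta\ge\eta_0$, then the sequence converges weakly to $\mu$.

We now introduce, at each time, an auxiliary field $w(z,\lambda)$ through the Riccati equation
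\begin{equation}
(\lambda-gG-P)\,w=\psi,\qquad G=\langle\psi,w\rangle .
\label{ric}
\end{equation}
It is shown in the Appendix that there is exactly one solution with $g|w|^2<1$ everywhere. It is analytic in $\lambda$ and satisfies
\begin{equation}
\|w\|_r\le\|\psi\|_r/\eta\qquad(2\le r\le\infty),
\label{wbound}
\end{equation}
together with the identity
\begin{equation}
-{\rm Im}\,G=\eta\,q+\frac\hbar2\,\partial_z\ell,\qquad q=\frac{|w|^2}{1-g|w|^2},\qquad \ell=-\frac1g\ln(1-g|w|^2).
\label{pos}
\end{equation}
Here $0\le\ell\le q$, and $\ell\to0$ as $z\to\pm\infty$. It is also shown there that $\int G\,dz$ is independent of time.

By (\ref{wbound}) this integral has modulus at most $N/\eta$, and by (\ref{pos}) its imaginary part is $-\eta\int q\,dz$. Fact (a) then defines a conserved positive measure $\nu^\hbar$, with
\begin{equation}
S_{\nu^\hbar}(\lambda)=\int G\,dz,\qquad \eta\int q\,dz=-{\rm Im}\,S_{\nu^\hbar}\le\frac B\eta .
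\label{inv}
\end{equation}
For one component, $\nu^\hbar$ is the rapidity distribution of \cite{bezzaz}.

The operator $R=(\lambda-P)^{-1}$ acts as $R\psi(z)=-i\int_0^\infty e^{i\lambda s}\psi(z-\hbar s)\,ds$, and so has norm at most $1/\eta$ on every $L^r$. Equation (\ref{ric}) can be written as
\begin{equation}
w=R\psi+gR(Gw).
\label{fix}
\end{equation}
Since $\|Gw\|_{4/3}\le\|\psi\|_4\|w\|_4^2$, H\"older's inequality and (\ref{wbound}) give
\begin{equation}
\big\|G-\langle\psi,R\psi\rangle\big\|_1\le\frac{g}{\eta^3}\int\rho^2dz .
\label{key}
\end{equation}
The integral of $\langle\psi,R\psi\rangle$ over $z$ is $S_{\mu_t^\hbar}$. In particular, $\nu^\hbar$ has mass $N$.

\section{Final velocity distribution of the beam}

Let us first show that the beam relaxes to $\nu^\hbar$ on a time scale independent of $\hbar$. We use the pseudo-conformal quantity \cite{ginibre}
\begin{equation}
Y(t)=\|(z-tP)\psi\|_2^2+gt^2\!\int\rho^2dz=\int z^2\rho\,dz-2t\int zj\,dz+2Et^2 .
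\end{equation}
The virial identities $\frac d{dt}\int z^2\rho=2\int zj$ and $\frac d{dt}\int zj=\|P\psi\|_2^2+\frac g2\int\rho^2$ give $Y'=gt\int\rho^2$. This is at most $2Et$, so that $Y(1)\le B$. It is also at most $Y/t$, so that $Y(t)\le Bt$ for $t\ge1$. Thus
\begin{equation}
\|(z/t-P)\psi\|_2^2+g\int\rho^2dz\le\frac Bt\qquad(t\ge1).
\label{decay}
\end{equation}
With $X=z/t$, the resolvent identity gives
\[
(\lambda-X)^{-1}\psi-R\psi=R\Big[(\lambda-X)^{-1}(X-P)\psi+\frac{i\hbar}t(\lambda-X)^{-2}\psi\Big].
\]
Using this, (\ref{key}) and (\ref{decay}), we obtain for $t\ge1$
\begin{equation}
|S_{\mu_t^\hbar}-S_{\nu^\hbar}|\le\frac B{\eta^3t},\qquad
|S_{\theta_t^\hbar}-S_{\mu_t^\hbar}|\le\frac B{\eta^2\sqrt t}+\frac{\hbar B}{\eta^3t}.
\label{relax}
\end{equation}
For one component and fixed $\hbar$, the resulting convergence is a weak form of the Zakharov-Manakov law \cite{zm}. Here we need its uniformity in $\hbar$.

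It remains to evaluate $\nu^\hbar$ at $t=0$. Take $\eta^2\ge8gK$. By (\ref{wbound}) we then have $g|G|\le gK/\eta\le\eta/8$. We may therefore integrate (\ref{ric}) from $-\infty$ as a linear equation for $w$. Taking the inner product with $\psi_0^\hbar(z)$ gives a closed scalar equation,
\begin{equation}
G(z)=-i\int_0^\infty\exp\Big[i\lambda s-ig\int_0^sG(z-\hbar s')\,ds'\Big]\,C^\hbar(z,s)\,ds .
\label{closed}
\end{equation}
We compare it with the equation obtained by setting $\hbar=0$, namely
\begin{equation}
G_0=-i\int_0^\infty e^{i(\lambda-gG_0)s}\,C(z,s)\,ds=\int\frac{f(z,dv)}{\lambda-gG_0-v}.
\label{pastur}
\end{equation}

This is Pastur's equation of random matrix theory. Let
\begin{equation}
\sigma_\tau(dv)=\frac1{2\pi\tau}\sqrt{(4\tau-v^2)_+}\;dv
\end{equation}
be the semicircle law of variance $\tau$. It is known \cite{pastur,biane} that, for any probability measure $\mu$ and any $\eta>0$, the equation $m=S_\mu(\lambda-\tau m)$ has a unique solution with ${\rm Im}\,m<0$. This solution is the Cauchy transform of a probability measure, the free convolution $\mu\boxplus\sigma_\tau$ \cite{voiculescu}. Hence (\ref{pastur}) defines $G_0(z,\lambda)$ as the transform of the measure $n(z,\cdot)$ in
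\begin{equation}
n(z,\cdot)=\rho_0(z)\left[\frac{f(z,\cdot)}{\rho_0(z)}\boxplus\sigma_{g\rho_0(z)}\right],\qquad \nu=\int n(z,\cdot)\,dz ,
\label{nu}
\end{equation}
where $n=0$ if $\rho_0=0$. In particular, $|G_0|\le\rho_0/\eta\le K/\eta$.

Let us subtract (\ref{pastur}) from (\ref{closed}). Both exponents have real part at most $-\eta s/2$, so the exponentials differ by at most $e^{-\eta s/2}$ times the difference of the exponents. Since $|C|\le K$, we find
\[
\|G-G_0\|_1\le\int_0^\infty e^{-\eta s/2}\big[gKs\,\|G-G_0\|_1+\varepsilon_\hbar(s)\big]\,ds ,
\]
where
\[
\varepsilon_\hbar(s)=\|C^\hbar(\cdot,s)-C(\cdot,s)\|_1+gK\int_0^s\|G_0(\cdot-\hbar s')-G_0\|_1\,ds' .
\]
The norm $\|G-G_0\|_1$ is finite, and its coefficient on the right is $4gK/\eta^2\le1/2$. Therefore
\begin{equation}
|S_{\nu^\hbar}-S_\nu|\le\|G-G_0\|_1\le2\int_0^\infty e^{-\eta s/2}\,\varepsilon_\hbar(s)\,ds .
\label{semi}
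\end{equation}
Now $\varepsilon_\hbar(s)\le{\rm const}\,(1+s)$, and $\varepsilon_\hbar(s)\to0$ for each $s$, by (\ref{h2}) and the continuity of translations in $L^1$. The right-hand side of (\ref{semi}) thus tends to zero. The masses converge by (\ref{h2}) with $s=0$, so fact (c) gives $\nu^\hbar\to\nu$. Together with (\ref{relax}), this proves our first result.

{\it Under the assumptions (\ref{h1}) and (\ref{h2}), and with $\nu$ given by (\ref{nu}),
\begin{equation}
\mu_t^\hbar\to\nu\quad\text{and}\quad\theta_t^\hbar\to\nu\qquad\text{weakly, as }t\to\infty\text{ and }\hbar\to0 ,
\label{main}
\end{equation}
with no relation imposed between $t$ and $\hbar$.}

Each slice of the initial beam therefore contributes separately to the final state, although the slices interact strongly during the expansion. The order of the slices and the steepness of the profile play no role.

For smooth data the argument also gives a rate. Suppose that $\|C^\hbar-C\|_1/\hbar$ and $\|\partial_zC\|_1$ are bounded by a fixed polynomial in $s$. Subtracting (\ref{pastur}) from its translate, as above, gives $\|G_0(\cdot-y)-G_0\|_1=O(|y|)$. It follows that $S_{\mu_t^\hbar}-S_\nu=O(\hbar+1/t)$ for $\eta^2\ge8gK$.

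The Cauchy-Schwarz inequality, applied to (\ref{pastur}), gives
\[
|G_0|^2\le\rho_0\,\frac{-{\rm Im}\,G_0}{\eta-g\,{\rm Im}\,G_0}\le\frac{\rho_0}g .
\]
Consequently $\nu$ has a bounded density,
\begin{equation}
\frac{d\nu}{dv}\le\frac1{\pi g}\int c_s(z)\,dz<\infty .
\label{ac}
\end{equation}
No finite fraction of the beam can end up at rest, or at any other single velocity.

Finally, (\ref{h2}) cannot be replaced by weak convergence of $W$. Take a real amplitude $A\neq0$, smooth and compactly supported, and $b>0$. The mixture $(A/\sqrt2)(e^{ibz/\hbar},e^{-ibz/\hbar})$ and the coherent superposition $\sqrt2A\cos(bz/\hbar)$ have the same weak limits of $W$ and of $\mu_0^\hbar$. For both, $\psi$ and $P\psi$ are bounded in $L^2\cap L^\infty$. Inserting $R\psi=(\psi+RP\psi)/\lambda$ and its analogue for $R^*$ in (\ref{fix}), we get on the imaginary axis
\[
S_{\nu^\hbar}-S_{\mu_0^\hbar}=g\int\langle R^*\psi,Gw\rangle\,dz=\frac g{\lambda^3}\int|\psi_0^\hbar|^4dz+O(\eta^{-4}),
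\]
uniformly in $\hbar$. The last integral tends to $\int A^4$ for the mixture and to $\frac32\int A^4$ for the superposition. Their final distributions are therefore different, and phase coherence between overlapping streams does affect the outcome.

\section{Saturation of self-phase modulation}

The final state alone does not exclude a stronger deceleration at some intermediate time. Let us therefore fix any $t$, and let $\rho$ and $j$ now denote weak limits of $\rho^\hbar(\cdot,t)$ and $j^\hbar(\cdot,t)$ along a sequence $\hbar\to0$. Such limits exist, because the energy bounds these functions in $L^2$ and $L^{4/3}$, respectively. For any bounded set $\Omega$ we have $|\int_\Omega j^\hbar|^2\le2B\int_\Omega\rho^\hbar$. Hence $j$ vanishes where $\rho$ does, and we can write $j=\rho u$. The macroscopic velocity $u(z,t)$ measures the chirp of the beam.

Choose a smooth, compactly supported $\chi\ge0$ with unit integral. Put $\bar\rho=\chi*\rho$ and $\bar\rho\bar u=\chi*j$. The functions $\chi*G^\hbar$ are analytic in $\lambda$, and they and their $z$-derivatives are bounded by ${\rm const}/\eta$. Along a subsequence they converge locally uniformly to a function $\Gamma(z,\lambda)$.

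When (\ref{pos}) is convolved with $\chi$, its last term is at most $\hbar\|\chi'\|_\infty B/2\eta^2$, by (\ref{inv}). Therefore
\begin{equation}
-{\rm Im}\,\Gamma=\lim_{\hbar\to0}\eta\,\chi*q^\hbar\ge0 ,
\label{gam}
\end{equation}
and $\Gamma(z,\cdot)$ is the transform of a positive measure $\nu_z$. Fatou's lemma, (\ref{inv}) and $\nu^\hbar\to\nu$ give $\int(-{\rm Im}\,\Gamma)\,dz\le-{\rm Im}\,S_\nu$. Letting $\eta\to0$, we obtain
\begin{equation}
\int\nu_z\,dz\le\nu .
\label{dom}
\end{equation}

Next, we insert $R=1/\lambda+P/\lambda^2+PRP/\lambda^2$ in $\chi*\langle\psi,R\psi\rangle$. The imaginary part of $\chi*\langle\psi,P\psi\rangle$ equals $-\frac\hbar2\chi'*\rho^\hbar$ and vanishes in the limit. The third term is $O(\eta^{-3})$ uniformly in $\hbar$, after one factor $P$ is moved onto $\chi\psi$. By (\ref{key}) we then have
\begin{equation}
\Gamma=\frac{\bar\rho}\lambda+\frac{\bar\rho\bar u}{\lambda^2}+O(\eta^{-3}).
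\label{expand}
\end{equation}
Thus $\nu_z$ has mass $\bar\rho$ and mean $\bar u$.

We now show that the interaction forces $\nu_z$ to be at least as broad as a semicircle. Consider a point where $\bar\rho>0$, so that ${\rm Im}\,\Gamma<0$. The function $h(x)=x/(1-gx)$ is convex and increasing on $[0,1/g)$. The inequalities of Jensen and Cauchy-Schwarz give
\[
\chi*q^\hbar\ \ge\ h\big(\chi*|w|^2\big)\ \ge\ h\left(\frac{|\chi*G^\hbar|^2}{\chi*\rho^\hbar}\right).
\]
The left-hand side stays bounded. Passing to the limit with (\ref{gam}), we find $g|\Gamma|^2<\bar\rho$ and $-{\rm Im}\,\Gamma\ge\eta\,h(|\Gamma|^2/\bar\rho)$. The second inequality can be written as
\begin{equation}
{\rm Im}\,Z\ge\eta,\qquad Z(\lambda)\equiv\frac{\bar\rho}\Gamma+g\Gamma .
\label{Z}
\end{equation}

With $\tau=g\bar\rho$, the number $m=\Gamma/\bar\rho$ solves $\tau m^2-Zm+1=0$ and has $\tau|m|^2<1$. The two roots have product $1/\tau$, and the smaller one is $S_{\sigma_\tau}(Z)$. Hence
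\begin{equation}
\Gamma(z,\lambda)=\bar\rho\int\frac{\sigma_{g\bar\rho}(dx)}{Z(\lambda)-x}.
\end{equation}
For each real $x$, (\ref{Z}) and fact (a) show that $1/(Z-x)$ is the transform of a positive measure $\kappa_x$. Kernels of this kind are familiar in free probability \cite{biane2}. By (\ref{expand}), $Z=\lambda-\bar u+O(1/\eta)$ on the imaginary axis, so fact (b) shows that $\kappa_x$ has unit mass and mean $\bar u+x$. We have thus found that $\nu_z=\bar\rho\int\kappa_x\,\sigma_{g\bar\rho}(dx)$. For any convex $\varphi\ge0$, Jensen's inequality gives
\[
\int\varphi\,d\nu_z\ge\bar\rho\int\varphi(\bar u+x)\,\sigma_{g\bar\rho}(dx).
\]

We integrate this over $z$, use (\ref{dom}), and let $\chi$ shrink to a delta function. Then $(\bar\rho,\bar u)\to(\rho,u)$ at almost every point where $\rho>0$, and Fatou's lemma yields our second result.

{\it Under the assumptions (\ref{h1}) and (\ref{h2}), every quasi-classical limit $(\rho,u)$ satisfies, at every time and for every convex $\varphi:\mathbb R\to[0,\infty)$,
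\begin{equation}
\int dz\,\rho\int\varphi(u+x)\,\sigma_{g\rho}(dx)\ \le\ \int\varphi\,d\nu .
\label{convex}
\end{equation}
In particular, let $v_-$ and $v_+$ be the infimum and supremum of the support of $\nu$. Then, for almost every $z$ with $\rho(z,t)>0$,}
\begin{equation}
v_-+2\sqrt{g\rho(z,t)}\ \le\ u(z,t)\ \le\ v_+-2\sqrt{g\rho(z,t)} .
\label{limit}
\end{equation}

The last statement follows by taking for $\varphi(v)$ the distance from $v$ to $[v_-,v_+]$. It also bounds the compression of the beam, since it implies $g\rho\le(v_+-v_-)^2/16$. For Maxwellian beams $v_\pm$ are infinite, but (\ref{convex}) still controls the tails of $u$.

The integrands on the left of (\ref{convex}) are the kinetic entropies of the shallow water equations \cite{lpt}, and (\ref{limit}) has the form of their invariant region. Here these bounds hold even though $\rho$ and $u$ need not satisfy any closed fluid equations.

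The bound (\ref{convex}) is optimal for every initial state, because its left-hand side tends to its right-hand side as $t\to\infty$. Indeed, (\ref{main}) shows that the distribution of $z/t$ with weight $\rho\,dz$ tends to $\nu$. Moreover, (\ref{decay}) gives $\|j^\hbar-z\rho^\hbar/t\|_1\le B/\sqrt t$, and this bound survives the weak limit. The distribution of $u$ therefore also tends to $\nu$. The left-hand side of (\ref{convex}) is at least $\int\rho\,\varphi(u)\,dz$, whose lower limit is then at least $\int\varphi\,d\nu$. For the same reason, neither constant in (\ref{limit}) can be improved.

\section{Bogoliubov oscillations and the stopping condition}

Let us now compute $v_-$. The calculation of $v_+$ is symmetric. At a point with $\rho_0(z)>0$ we define
\begin{equation}
\Lambda(c)=c+g\int\frac{f(z,dv)}{c-v},\qquad \Lambda'(c)=1-g\int\frac{f(z,dv)}{(c-v)^2}.
\label{Lambda}
\end{equation}
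This is the generating function of the Benney equations \cite{benney,gibbons}. After an integration by parts, $\Lambda'(\omega/k)=0$ is the kinetic dispersion relation for Bogoliubov oscillations found in \cite{mbs}. On the other hand, (\ref{pastur}) says that $p=\lambda-gG_0$ is the only solution of $\Lambda(p)=\lambda$ in the upper half-plane.

Let $a$ and $\lambda_-$ be the lower ends of the supports of $f(z,\cdot)$ and $n(z,\cdot)$. We relate them by the usual argument for free convolutions \cite{biane}. On $(-\infty,a)$ the function $\Lambda$ is concave and tends to $-\infty$ on the left. Near a point where $\Lambda'>0$, its local inverse preserves the upper half-plane and must coincide with $p$. Then $G_0$ is real on an interval around $\Lambda(c)$, and $n$ has no mass there. These values $\Lambda(c)$ fill $(-\infty,\sup\Lambda)$, so that $\lambda_-\ge\sup\Lambda$.

Conversely, on $(-\infty,\lambda_-)$ the function $p$ is real and analytic, with $p'>1$. The relation $S_f(p)=G_0$ shows that $S_f$ has real boundary values on the half-line $p((-\infty,\lambda_-))$, which must therefore lie below $a$. As $\lambda=\Lambda(p)$ there, we get $\lambda_-\le\sup\Lambda$. We conclude that
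\begin{equation}
v_-=\operatorname*{ess\,inf}_{\rho_0(z)>0}\ \sup_{c<a(z)}\left[c-g\int\frac{f(z,dv)}{v-c}\right],
\label{edge}
\end{equation}
where the supremum is $-\infty$ if $a=-\infty$. If the slice carries an undamped Bogoliubov wave slower than all of its atoms, the supremum is attained at the phase velocity of that wave. Otherwise it is approached as $c\to a$.

Equations (\ref{main}), (\ref{ac}) and (\ref{limit}) now give the stopping condition in the quasi-classical limit. {\it If $v_-\ge0$, the macroscopic velocity is positive almost everywhere in the beam at every time, and the fraction of atoms finally moving backward is zero. If $v_-<0$, this fraction is $\nu((-\infty,0))/\nu(\mathbb R)$, and it is positive.}

Let us illustrate this with the cold Gaussian beam of \cite{mbs}, for which $f=I_0e^{-z^2/L^2}\delta(v-v_0)$. The free convolution reduces to a shifted semicircle, and we recover the type of distribution known for cold gases \cite{jlm,campbell},
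\begin{equation}
\frac{d\nu}{dv}=\frac1{2\pi g}\int\Big[4gI_0e^{-z^2/L^2}-(v-v_0)^2\Big]_+^{1/2}dz .
\end{equation}
Part of the beam is turned back if and only if $v_0<2\sqrt{gI_0}$. The growth of the chirp found in \cite{mbs} is thus a transient, and no part of a cold beam faster than twice its peak sound speed ever stops.

For a warm beam, with velocities spread uniformly over $[v_0-b,v_0+b]$, the dispersion relation gives $(c-v_0)^2=b^2+c_s^2$. Equation (\ref{edge}) then leads to
\begin{equation}
v_\pm=v_0\pm\left[\sqrt{b^2+c_0^2}+\frac{c_0^2}b\,\operatorname{arsinh}\frac b{c_0}\right],
\end{equation}
where $c_0$ is the peak value of $c_s$. The bracket tends to $2c_0$ as $b\to0$, and to $b$ when the interaction is removed.

As a last example we take two equal, mutually incoherent streams with velocities $v_0\pm b$. With $x=c-v_0$, the dispersion relation has the roots
\begin{equation}
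x_\pm^2=b^2+\tfrac12c_s^2\pm\tfrac12c_s\sqrt{c_s^2+8b^2}.
\end{equation}
For $0<b<c_s$ the root $x_-$ is imaginary. The growth rate $|kx_-|$ is then unbounded in $k$, which is the source of the ill-posedness of the kinetic equation. Our results still apply. The final distribution follows from (\ref{pastur}), which is now a cubic equation, and its edges are
\begin{equation}
v_\pm=v_0\pm x_+\left(1+\frac{c_s^2}{x_+^2-b^2}\right),
\end{equation}
evaluated at the peak density, with $x_+>0$.

\section{Conclusions}

We have determined the final velocity distribution of a self-modulated Bose beam in the quasi-classical limit, with no smallness, smoothness or stability condition on its initial phase space distribution. Each local velocity distribution is broadened by free convolution with a semicircle of radius $2c_s$. The same law bounds the flow at all intermediate times. Self-deceleration therefore saturates, at a level given by (\ref{edge}), and a finite fraction of the atoms is never left at rest.

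The results concern the mean-field model (\ref{gpe}) in one dimension, with repulsive interactions and no axial potential. They exclude initial interference fringes on the scale $\hbar$, which we have shown to change the outcome. We have bounded the macroscopic fields at finite times, but we have not determined the Wigner function there, nor shown that its quasi-classical limit is unique. If unstable beams admit several limits, all of them obey (\ref{convex}) and have the same final velocity distribution.

\newpage

{\bf APPENDIX: Derivation of the invariant distribution}

Equation (\ref{ric}) is the Riccati form of the scattering problem of \cite{manakov}, and identities like (\ref{pos}) are used in layer stripping \cite{sylvester}. We give a direct derivation, valid for any number of components.

Let $\psi\in H^1$, so that $\psi$ is continuous and vanishes at infinity. Choose a half-line $z\le z_0$ on which $|\psi|\le M$, with $8gM^2\le\eta^2$. The operator $R$ involves only values to the left of $z$. On this half-line the right-hand side of (\ref{fix}) maps the ball $\sup|w|\le2M/\eta$ into itself, with Lipschitz constant $4gM^2/\eta^2\le1/2$. Its fixed point is analytic in $\lambda$ and has $g|w|^2\le1/2$.

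We continue this solution to the right by the differential equation $\hbar\,\partial_zw=i(\lambda-gG)w-i\psi$, which implies
\begin{equation}
\frac\hbar2\,\partial_z|w|^2=-\eta|w|^2-(1-g|w|^2)\,{\rm Im}\,G .
\label{modulus}
\end{equation}
The right-hand side is negative when $g|w|^2=1$, so this value is never reached. The solution therefore exists on the whole line and remains analytic in $\lambda$. Dividing (\ref{modulus}) by $1-g|w|^2$ gives (\ref{pos}). Equation (\ref{modulus}) also gives $\hbar\,\partial_z|w|\le-\eta|w|+|\psi|$ almost everywhere, and hence
\begin{equation}
|w(z)|\le\int_0^\infty e^{-\eta s}|\psi(z-\hbar s)|\,ds .
\end{equation}
This proves (\ref{wbound}) and the decay of $w$ at both ends. It also places any solution with $g|w|^2<1$ in the ball used above, which proves uniqueness.

Let us turn to the time dependence, first for a solution of (\ref{gpe}) in $H^4$. Conservation of $N$ and $E$ bounds $|\psi|$ by some $M$ for all $z$ and $t$. We take $\eta^2\ge8gM^2$, so that the contraction argument works on the whole line. By the implicit function theorem, $w$ is continuously differentiable in $t$ in the supremum norm. The differential equation then shows that all derivatives of $w$ used below are bounded and continuous. We define
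\begin{gather*}
T=i\hbar\,\partial_t-\tfrac12P^2,\qquad D=\lambda-gG-P,\qquad U=g\rho+g(PG),\\
J=\lambda G-\tfrac g2G^2-\rho-\tfrac12(PG),\qquad \Delta=i\hbar\,\partial_tG-(PJ),\qquad \xi=(T-U)w ,
\end{gather*}
where $(PG)$ denotes the function $-i\hbar\,\partial_zG$, and similarly for $(PJ)$.

Expanding the operator products gives
\[
(T-g\rho)D-D(T-U)=-g\Delta .
\]
We apply this to $w$. Since $Dw=\psi$ and $(T-g\rho)\psi=0$, we obtain
\begin{equation}
D\xi=g\Delta\,w .
\label{res}
\end{equation}

A second relation follows by differentiating $G=\langle\psi,w\rangle$ in time,
\[
i\hbar\,\partial_tG=\langle\psi,\xi\rangle+\tfrac12\big(\langle\psi,P^2w\rangle-\langle P^2\psi,w\rangle\big)+gG\,(PG).
\]
By the rule $P\langle\psi,w\rangle=\langle\psi,Pw\rangle-\langle P\psi,w\rangle$, the middle term equals $P[\langle\psi,Pw\rangle-\frac12(PG)]$. Equation (\ref{ric}) gives $\langle\psi,Pw\rangle=\lambda G-gG^2-\rho$. The last two terms thus add up to $(PJ)$, which means that $\Delta=\langle\psi,\xi\rangle$.

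As $\xi$ is bounded, (\ref{res}) now becomes
\[
\xi=gR\big(G\xi+\langle\psi,\xi\rangle w\big).
\]
This implies $\|\xi\|_\infty\le(2gM^2/\eta^2)\|\xi\|_\infty\le\frac14\|\xi\|_\infty$. Hence $\xi=0$ and $\Delta=0$, or
\begin{equation}
\partial_tG+\partial_zJ=0 .
\end{equation}
The flux $J$ is bounded on finite time intervals and vanishes as $z\to\pm\infty$. It follows that $\int G\,dz$ is conserved.

For two wave functions bounded by $M$, subtracting the two versions of (\ref{fix}) gives $\|w-\tilde w\|_2\le(3/\eta)\|\psi-\tilde\psi\|_2$ when $\eta^2\ge8gM^2$. The conservation law therefore extends by approximation to all solutions in $H^1$, for large $\eta$. Since $\int G\,dz$ is analytic in $\lambda$, it holds for all $\eta>0$.

\end{document}
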